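# The spectrum of the Dirichlet $p$-Laplacian need not be discrete

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $1<p<2$ and every $N\ge2$ we construct a bounded domain in $\mathbb R^N$ on which the Dirichlet $p$-Laplacian has infinitely many distinct eigenvalues in a bounded interval.

## 1. Introduction

A domain is a connected open set. The spectrum of a bounded domain $\Omega\subset\mathbb R^N$ is the set of $\lambda$ for which
$$-\Delta_pu=\lambda|u|^{p-2}u,\qquad u\in W^{1,p}_0(\Omega),$$
has a nonzero weak solution. The spectrum is closed, its least element is isolated, and it contains the divergent Ljusternik–Schnirelman (LS) sequences. It is discrete when $p=2$ or $N=1$. Whether it is always discrete is a long-standing question; see Lindqvist [12] and, for its status in 2026, Bobkov [6].

The strongest earlier results in this direction known to me are the following.

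- Binding and Rynne [4] obtained any prescribed finite number of non-LS eigenvalues, for periodic or Neumann problems with a weight or a potential.
- Brasco and Franzina [7] obtained a non-discrete spectrum for a different problem, with an $L^q$ constraint, $q<p$, on disconnected sets.
- For the problem above, Bobkov [6] showed that a non-LS eigenvalue exists when $p>2$ is close to $2$ and $\Omega$ is a nearly square rectangle.

We answer the discreteness question in the negative.

**Theorem 1.** *Let $1<p<2$ and $N\ge2$. There is a bounded domain $\Omega\subset\mathbb R^N$ whose spectrum contains a bounded, strictly increasing sequence. Its limit is a non-isolated eigenvalue. For $N=2$, one can take $\Omega$ to be the unit disc minus a relatively closed set of area zero.*

Since LS sequences diverge, we also get the following.

**Corollary 2.** *On this domain, infinitely many eigenvalues belong to none of the LS sequences defined by the genus, the cohomological index and the cogenus.*

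Our domains are not Lipschitz. We do not decide the question for smooth domains or for $p>2$, nor whether the spectrum is always countable.

**Method.** We use two ideas from Bobkov's paper on Pleijel's theorem [5]. The first is to limit the number of nodal domains by comparing the Faber–Krahn inequality with the minimax bound given by rotating half-ball eigenfunctions. The second is to cap off a family of sign-changing functions by hidden convexity [5, Lemma 4.1]. Together they give an eigenfunction $u$ with two nodal domains which is *unstable* for a partition energy $J$. For $p=2$, the link between nodal deficiency and instability is studied in [2].

We then cut many tiny slits along the nodal line of $u$, with small $p$-capacity but large $2$-capacity (compare [9]). The nonlinear problem hardly changes, but the second variation at $u$ sees a wall. So $u$ becomes a strict local minimum of $J$, up to scaling, and its eigenvalue survives all small later perturbations. The mountain pass out of this well gives a new unstable eigenfunction with a slightly larger eigenvalue, and we repeat.

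To obtain an *open* limit set, later slits must avoid a growing sequence of compact sets. This requires the new eigenfunction to be close to the old one, which we arrange in Section 5.

## 2. Setting and tools

Fix $1<p<2$, and let $D$ be the unit disc in the $(x,y)$-plane. Put
$$\omega=(1+y/L)^{N-2},\qquad d\omega=\omega\,dx\,dy,\qquad \kappa=\sup_D\omega/\inf_D\omega,$$
where $L>1$ is so large that
$$\kappa^4<(36/35)^{p/2}.\tag{1}$$
For open $O\subset D$ let $X(O)=W_0^{1,p}(O)$, with functions extended by zero. Set
$$E(v)=\int|\nabla v|^pd\omega,\qquad M(v)=\int|v|^pd\omega,\qquad R=E/M,\qquad\|v\|=E(v)^{1/p}.$$
From now on, eigenfunctions and eigenvalues of $O$ are critical points and values of $R$ on $X(O)\setminus\{0\}$. *Normalized* means $M=1$.

For $N=2$ this is the original problem. For $N\ge3$, an eigenfunction of a domain $O$ lifts to an eigenfunction of $-\Delta_p$, with the same eigenvalue, on the bounded domain
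$$\{(x,z)\in\mathbb R\times\mathbb R^{N-1}:(x,|z|-L)\in O\}.$$
To see this, average test functions over rotations in $z$. It therefore suffices to treat the weighted planar problem.

For sign-changing $v=v^+-v^-$ define
$$J(v)=\max\{R(v^+),R(v^-)\}.$$
This is continuous on the open set of sign-changing functions, and
$$R(av^+-bv^-)\le J(av^+-bv^-)=J(v)\qquad(a,b>0).\tag{2}$$
A sign-changing eigenfunction with eigenvalue $\lambda$ has $R(u^\pm)=\lambda$. We call it **unstable** if it is not a local minimizer of $J$ in $X(O)$.

### Standard facts

We use the following; for the regularity and spectral statements see [1, 12, 14, 16].

**(S1)** Normalized eigenfunctions with bounded eigenvalues are bounded in $L^\infty$, uniformly in $O$. They satisfy interior $C^{1,\alpha}$ bounds that depend on $O$ only through the distance to $\partial O$.

**(S2)** On a domain, $\lambda_*(O)=\min R$ is simple. It is the only eigenvalue with a one-signed eigenfunction, and that eigenfunction has no zeros.

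**(S3)** Lattice operations are continuous in $W^{1,p}$. If $f\in W^{1,p}(O)$ and $|f|\le v\in X(O)$, then $f\in X(O)$. If $v\in X(O)\cap C(O)$ and $O'$ is a union of components of $\{v\ne0\}$, then $v1_{O'}\in X(O')$.

Write $O_n\to O$ if $O_n\subset O$ and $\operatorname{dist}(v,X(O_n))\to0$ for every $v\in X(O)$. In that case $|O\setminus O_n|\to0$. The nearest-point projections $\pi_n:X(O)\to X(O_n)$ are continuous and tend to the identity uniformly on compact sets. Separability permits diagonal arguments for this convergence. By (S3), the intersection of two sequences converging to $O$ converges to $O$.

Since $p<2$, cutoff functions show that deleting $m_n$ closed discs of radius $d_n$ gives a convergent sequence if $m_nd_n^{2-p}\to0$. In particular, deleting a relatively closed discrete set does not change $X(O)$.

**(S4)** If $O_n\to O$, normalized eigenfunctions $u_n$ of $O_n$ with bounded eigenvalues have a subsequence converging strongly to an eigenfunction of $O$. Indeed, take a weak limit $u$, test with $u_n-\pi_nu$, and use uniform convexity. The same argument gives the Palais–Smale condition.

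**Lemma 3 (deformation).** *Let $A_k\subset X(O)\cap\{M=1\}$ be compact, with $\max_{A_k}R\to c$. Let $\mathcal K$ be the set of eigenfunctions with eigenvalue $c$ that are subsequential limits of functions $f_k\in A_k$ with $R(f_k)\ge c$. Let $\mathcal U\supset\mathcal K$ be open and let $c'<c$. For large $k$, $A_k$ can be deformed in $X(O)\setminus\{0\}$ into $\{R<c\}\cup\mathcal U$, without increasing $R$ or moving points where $R\le c'$.*

*Proof.* Choose $\delta_k\downarrow0$ with $\max_{A_k}R\le c+\delta_k^2$. Let $A_k'$ consist of the $v\in A_k$ with $R(v)\ge c$ whose closed $\delta_k$-ball is not contained in $\mathcal U$.

For large $k$ we have $\|R'\|\ge8\delta_k$ at all points within $2\delta_k$ of $A_k'$ where $|R-c|\le2\delta_k^2$. Otherwise the Palais–Smale condition gives a point of $\mathcal K\setminus\mathcal U$.

The quantitative deformation lemma [17, Lemma 2.3] now pushes $A'_k$ below $c$. It does not increase $R$, moves points by at most $\delta_k$, and fixes $\{R<c-2\delta_k^2\}$. ∎

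### Admissible triples

Let $\lambda_D$ be the first *unweighted* eigenvalue of $D$, and put
$$\Lambda=\kappa^{-1}3^{p/2}\lambda_D.$$
Call $(\Omega,u,\lambda)$ **admissible** if $\Omega\subset D$ is a domain and $u$ is a normalized sign-changing eigenfunction with eigenvalue $\lambda<\Lambda$.

By Faber–Krahn, each nodal domain of $u$ then has area greater than $\pi/3$. Hence the sets $\Omega^\pm=\{\pm u>0\}$ are connected. Write
$$Z=\{u=0\}\cap\Omega,\qquad S=Z\cap\{\nabla u=0\},\qquad\Gamma=Z\setminus S,\qquad\Omega^*=\Omega\setminus S.$$

**Lemma 4.** *The set $S$ is discrete. The set $\Gamma$ is a nonempty one-dimensional $C^2$ submanifold, dense in $Z$. In particular $|Z|=0$.*

*Proof.* Planar unique continuation for such equations is due to Mercuri [13]. We include the short reduction to linear theory that is available for $p<2$.

Since $\Delta_pu\in L^\infty_{\rm loc}$, we have $|\nabla u|^{p-2}\nabla u\in W^{1,2}_{\rm loc}$ by [8]. As $p<2$ and $\nabla u$ is locally bounded, $u\in W^{2,2}_{\rm loc}$. Let $(a_{ij})=I+(p-2)\nabla u\otimes\nabla u/|\nabla u|^2$, and $(a_{ij})=I$ where $\nabla u=0$. Then, almost everywhere,
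$$|a_{ij}u_{ij}|\le\lambda|u|^{p-1}|\nabla u|^{2-p}+C|\nabla u|\le C(|u|+|\nabla u|).$$
So $u$ solves a linear uniformly elliptic equation with bounded measurable coefficients.

We use two facts from the planar theory of Bers and Nirenberg [3]. Such an equation has a positive $C^1\cap W^{2,2}$ solution $h$ on each small disc. If there is no zeroth-order term, the gradient of a nonconstant solution has isolated zeros. Applying the second fact to $u/h$, we see that each point of $S$ is isolated in $S$ or interior to $S$. Since $\Omega$ is connected, $S$ is discrete.

Thus $\Omega^*$ is connected, so $\Gamma\neq\emptyset$. Schauder theory gives $u\in C^2$ near $\Gamma$. The strong maximum principle excludes isolated zeros, so $\Gamma$ is dense in $Z$. ∎

## 3. Mountain passes give unstable eigenfunctions

For sign-changing $v_0,v_1\in X(O)$, let $c_O(v_0,v_1)$ be the infimum of $\max J\circ\gamma$ over paths $\gamma$ of sign-changing functions in $X(O)$ from $v_0$ to $v_1$. The next proof combines the construction of [5, Lemma 4.1] with an argument in the spirit of Hofer [10].

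**Lemma 5.** *Let $O$ be a domain and suppose that $\max\{J(v_0),J(v_1)\}<c:=c_O(v_0,v_1)<\infty$. Let $\gamma_k$ be a minimizing sequence of paths. Then $c$ is an eigenvalue with an unstable eigenfunction that is a subsequential limit of normalized functions*
$$f_k=a_k\gamma_k(t_k)^+-b_k\gamma_k(t_k)^-,\qquad a_k,b_k>0,\qquad R(f_k)\ge c.$$

*Proof.* Let $e>0$ be the normalized first eigenfunction. For sign-changing $v$, let $\hat v^\pm$ be the normalizations of $v^\pm$. Define an arc $\alpha_v:[-2,2]\to\{M=1\}$ by
$$\alpha_v(s)=\Big(\frac{1+s}2\Big)^{1/p}\hat v^+-\Big(\frac{1-s}2\Big)^{1/p}\hat v^-\qquad(|s|\le1),$$
$$\alpha_v(\pm(1+s))=\pm\big((1-s)(\hat v^\pm)^p+se^p\big)^{1/p}\qquad(0\le s\le1).$$
It is jointly continuous in $(v,s)$. Hidden convexity, that is, $|\nabla(f^p+g^p)^{1/p}|^p\le|\nabla f|^p+|\nabla g|^p$ for $f,g\ge0$, gives $R\circ\alpha_v\le J(v)$.

Let $A_k$ be the image of the rectangle $[0,1]\times[-2,2]$ under $(t,s)\mapsto\alpha_{\gamma_k(t)}(s)$, and let $\mathcal K$ be as in Lemma 3. Since $c>\lambda_*(O)$, elements of $\mathcal K$ change sign. They are therefore limits of the stated form.

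Suppose none is unstable. Then $\mathcal K$ lies in the interior $\mathcal U$ of $\{J\ge c\}$. Lemma 3 gives a map $h$ of the rectangle into $\{R<c\}\cup\mathcal U$ with the same boundary values.

The open sets $\mathcal O_\pm=\{v:v^\pm\ne0,\ R(v^\pm)<c\}$ cover $\{R<c\}$, and their intersection is $\{J<c\}$. So the two open sets $h^{-1}(\mathcal O_\pm\cup\mathcal U)$ cover the rectangle. The points $(0,0)$ and $(1,0)$ are joined in each of them, by the upper and lower halves of the boundary respectively. By the Mayer–Vietoris sequence, they are joined in the intersection.

This gives a path in $\{J<c\}\cup\mathcal U$ from $\alpha_{v_0}(0)$ to $\alpha_{v_1}(0)$. These two open sets are disjoint, so the path lies in $\{J<c\}$. By (2), it extends within $\{J<c\}$ to a path from $v_0$ to $v_1$. This contradicts the definition of $c$. ∎

## 4. Stabilizing an eigenfunction by slits

Fix an admissible triple $(\Omega,u,\lambda)$. The functional $R$ is not $C^2$, so we work with exact second-order remainders.

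### 4.1. Local estimates

Write $\langle a\rangle=|a|^{p-2}a$. For scalars or vectors $a,b$ put
$$W_t(a,b)=t^{-2}\big(|a+tb|^p-|a|^p-pt\langle a\rangle\cdot b\big)\quad(t>0),\qquad W_0=\lim_{t\downarrow0}W_t\in[0,\infty].$$
This is convex in $b$, lower semicontinuous in $(t,a,b)$, and continuous where $a\ne0$. Also, $W_0$ is $2$-homogeneous in $b$. With constants depending only on $p$,
$$W_t(a,b)\asymp(|a|+t|b|)^{p-2}|b|^2.\tag{3}$$
We also use the convex functions
$$\varphi_t(b)=\int_0^{|b|}(1+ts)^{p-2}s\,ds\asymp(1+t|b|)^{p-2}|b|^2.$$
For $k,s\ge0$ they satisfy $\varphi_t(ks)\le\max(k^p,k^2)\varphi_t(s)$ and $s\varphi_t'(s)\le2\varphi_t(s)$.

Given a function $w$, put, on $\{u\neq0\}$,
$$g=w/u,\qquad\xi=u\nabla g,\qquad\mathcal P_t(w)=W_t\big((1+tg)\nabla u,\xi\big).$$

A **box** is a rectangle $Q=\{|x|<a,\ |y|<b\}\Subset\Omega$, in some Cartesian coordinates, with two properties. First, $\partial_yu>0$ on $\overline Q$. Second, either $u\ne0$ on $\overline Q$, or $\pm u>0$ on $\overline Q\cap\{\pm y\ge b/2\}$. Put $Q'=Q$ in the first case and $Q'=Q\cap\{|y|>b/2\}$ in the second. Every point where $\nabla u\ne0$ lies in arbitrarily small boxes. Write
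$$\mathcal N_Q(w)=\int_Q\varphi_t(w)+\varphi_t(\nabla w).$$

**Lemma 6.** *The following hold with constants independent of $t\ge0$ and $\delta>0$, and uniform under small $C^1(\overline Q)$ perturbations of $u$.*

1. *If $w\in W^{1,p}(Q)$, then $\int_{Q\cap\{|u|<\delta\}}W_t(u,w)\le C\delta^{p-1}\mathcal N_Q(w)$.*
2. *If also $w$ has zero trace on $Z\cap Q$, then $\int_{Q\cap\{|u|<\delta\}}|u|^{1-p}W_t(u,w)\le C\delta\,\mathcal N_Q(w)$.*
3. *If $w\in W^{1,p}_{\rm loc}(Q\setminus Z)$, then $\int_{Q\setminus Z}\varphi_t(g)+\varphi_t(\nabla w)\le C\int_Q\mathcal P_t(w)+C\int_{Q'}\varphi_t(w)$.*

*Proof.* We argue on almost every vertical segment, where $\partial_yu\asymp1$.

For 1, (3) gives $W_t(u,w)\le C|u|^{p-2}\varphi_t(w)$. Combine this with
$$\sup_y\varphi_t(w)\le C\int(\varphi_t(w)+\varphi_t(\partial_yw))\,dy,\qquad\int_{\{|u|<\delta\}}|u|^{p-2}dy\le C\delta^{p-1}.$$

For 2, the integrand equals $|u|W_t(1,g)\le C|u|\varphi_t(w/u)$. If $Q$ meets $Z$, Jensen's inequality on the segment starting at the zero of $u$ bounds this by $C\int\varphi_t(\partial_yw)\,dy$. Otherwise the claim is immediate.

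For 3, note that $\mathcal P_t\ge c(1+t|g|+t|\xi|)^{p-2}|\xi|^2$. Distinguishing whether or not $|\xi|$ is below a small multiple of $|g|$, we get, for each $\varepsilon>0$,
$$\varphi_t(\xi)+\varphi_t'(|g|)|\xi|\le\varepsilon\varphi_t(g)+C_\varepsilon\mathcal P_t.\tag{4}$$
Since $\nabla w=g\nabla u+\xi$, it suffices to bound $\int\varphi_t(g)$. On $Q'$ we have $\varphi_t(g)\le C\varphi_t(w)$.

If $Q\ne Q'$, take a cutoff $\zeta(y)$ that equals $1$ for $|y|\le b/2$ and vanishes near $\pm b$. The integral of $\partial_y(\zeta u\varphi_t(g))$ over the part of the segment where $|u|>\delta$ is nonpositive. Hence
$$c\int_{\{|u|>\delta\}}\zeta\varphi_t(g)\,dy\le\int_{\{|u|>\delta\}}\zeta\varphi_t'(|g|)|\xi|\,dy+C\int_{\{|y|>b/2\}}\varphi_t(w)\,dy.$$
Absorb using (4), let $\delta\to0$, and integrate in $x$. ∎

### 4.2. The second variation

A **core** is a compact set $G\subset\Omega^*$ together with two closed discs $\Delta_\pm\subset G\cap\Omega^\pm\cap\{\nabla u\ne0\}$. When we enlarge a core, we keep its discs. Put $\ell_\pm(w)=\int_{\Delta_\pm}w$.

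We use two spaces of functions that vanish on the nodal set outside $G$.

- $\mathcal H(u,G)$ consists of the $w\in H^1_{\rm loc}(\Omega^*)$ with zero trace on $\Gamma\setminus G$.
- $X(u,G)$ is the intersection of the spaces $X(O)$ over all open $O$ with $\{u\ne0\}\cup G\subset O\subset\Omega$.

Elements of $X(u,G)$ have zero trace on $\Gamma\setminus G$. By (S3), $X(u,G)$ contains every $v\in X(\Omega)\cap C(\Omega)$ that vanishes on $Z\setminus G$.

A **cutoff** for $G$ is a function $\chi\in C_c^\infty(\Omega\cap\{\nabla u\ne0\})$ with $0\le\chi\le1$ and $\chi=1$ near $Z\cap G$. Define $\mathcal F_t=\mathcal A_t-\mathcal B_t$, where
$$\mathcal A_t(w)=\int\big[\chi W_t(\nabla u,\nabla w)+(1-\chi)\mathcal P_t(w)\big]d\omega,$$
$$\mathcal B_t(w)=\int W_t(u,w)\Big(\lambda\chi-\frac{\langle\nabla u\rangle\cdot\nabla\chi}{\langle u\rangle}\Big)d\omega.$$
Here $w\in X(u,G)$ if $t>0$, and $w\in\mathcal H(u,G)$ if $t=0$. By Lemma 6, $\mathcal B_t(w)$ is finite.

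The next lemma localizes Picone's identity [1].

**Lemma 7.** *For $t>0$ and $w\in X(u,G)$,*
$$(E-\lambda M)(u+tw)\ge t^2\mathcal F_t(w).\tag{5}$$
*For $w\in\mathcal H(u,G)$, the value $q(w):=\mathcal F_0(w)\in(-\infty,\infty]$ does not depend on $\chi$.*

*Proof.* For (5), scaling reduces to $t=1$. Put $v=u+w$. Direct calculation gives
$$W_1(\nabla u,\nabla w)=|\nabla v|^p-\langle\nabla u\rangle\cdot\nabla(u+pw),\qquad\mathcal P_1=|\nabla v|^p-\langle\nabla u\rangle\cdot\nabla\frac{|v|^p}{\langle u\rangle}.$$
First let $v\in C_c^\infty(\{u\ne0\}\cup\operatorname{int}\{\chi=1\})$. Then $\phi=\chi(u+pw)+(1-\chi)|v|^p/\langle u\rangle$ belongs to $C_c^1(\Omega)$, and
$$\mathcal A_1(w)=E(v)-\int\langle\nabla u\rangle\cdot\nabla\phi\,d\omega-\int W_1(u,w)\frac{\langle\nabla u\rangle\cdot\nabla\chi}{\langle u\rangle}\,d\omega.$$
Since $\langle u\rangle\phi=|v|^p-\chi W_1(u,w)$, the equation for $u$ gives equality in (5).

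The general case follows by density. Indeed, $\mathcal A_1$ is lower semicontinuous by Fatou's lemma. The term $\mathcal B_1$ is continuous, because $W_1(u,w)\le C|w|^p$ and $\int_{\operatorname{supp}\chi}|u|^{1-p}|w|^p\le C\|w\|^p$. The last estimate follows on vertical segments of boxes, as $p-1<1$.

Now let $\zeta$ be the difference of two cutoffs, and put $\psi=\frac{p(p-1)}2w^2/u$. By Hardy's inequality, $w/u\in L^2$ and $\psi\in W^{1,1}$ near $\operatorname{supp}\zeta$. There,
$$W_0(\nabla u,\nabla w)-\mathcal P_0=\langle\nabla u\rangle\cdot\nabla\psi,\qquad W_0(u,w)=\langle u\rangle\psi.$$
So the two values of $\mathcal F_0(w)$ differ by $\int[\langle\nabla u\rangle\cdot\nabla(\zeta\psi)-\lambda\langle u\rangle\zeta\psi]\,d\omega=0$. ∎

**Definition.** The eigenfunction $u$ is **$G$-rigid** if both of the following hold.

- **(R1)** $q(w)>0$ for every nonzero $w\in\mathcal H(u,G)$ with $\ell_\pm(w)=0$.
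- **(R2)** Every eigenfunction of $\Omega$ with eigenvalue $\lambda$ that vanishes on $Z\setminus G$ is a multiple of $u$.

*Every admissible $u$ is rigid for $G=\Delta_+\cup\Delta_-$.* For (R1), take $\chi=0$. Then $q(w)\le0$ forces $g$ to be constant on each of $\Omega^\pm$, and $\ell_\pm(w)=0$ gives $w=0$. For (R2), such an eigenfunction has the form $au^+-bu^-$ by (S2). It is $C^1$ across $\Gamma$, so $a=b$.

Rigidity is unaffected by adding to $G$ a compact subset of $\{u\ne0\}$ or finitely many points of $\Gamma$.

### 4.3. Compactness

In this subsection, $G$ is a core for $u$, and $(\Omega_n,u_n,\lambda_n)$ are admissible triples such that
$$\Omega_n\to\Omega,\qquad\|u_n-u\|\to0,\qquad\Omega_n\supset U\text{ for a fixed open }U\supset G.\tag{6}$$
The constant sequence is allowed. By (S1), $u_n\to u$ in $C^1_{\rm loc}(U)$.

Fix a cutoff $\chi$ supported in $U$ that also equals $1$ near $\Delta_\pm$. For large $n$, $G$ is a core and $\chi$ is a cutoff for $u_n$. Cover $\operatorname{supp}\chi$ by finitely many boxes $Q\Subset U$, with union $T$. Choose them so that, for each box,

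- either $\chi\ge1/3$ on $Q$, or $\chi\le2/3$ on $Q$; and
- either $\chi\equiv1$ on $Q$, or $\overline Q$ misses $Z$, or $\overline Q$ misses $G$.

A superscript $n$ indicates a functional built from $u_n$.

**Lemma 8.** *Let $0\le t_n\to0$. Let $w_n\in X(u_n,G)$ if $t_n>0$, and $w_n\in\mathcal H(u_n,G)$ if $t_n=0$. Suppose*
$$\mathcal F^n_{t_n}(w_n)\le0,\qquad\ell_\pm(w_n)=0,\qquad\int_T\varphi_{t_n}(w_n)=1.$$
*Then $\int_T\varphi_{t_n}(\nabla w_n)$ is bounded. A subsequence converges weakly in $W^{1,p}(T)$ to the restriction of some nonzero $w\in\mathcal H(u,G)$ with $\ell_\pm(w)=0$ and $q(w)\le0$.*

*Proof.* **Bounds on $T$.** Write $\mathcal A^n,\mathcal B^n$ for the values at $w_n$, and put $\mathcal N^n=\int_T\varphi_{t_n}(w_n)+\varphi_{t_n}(\nabla w_n)<\infty$. Use (3) on boxes where $\chi\ge1/3$ and Lemma 6(3) on the others. This gives $\mathcal N^n\le C\mathcal A^n+C$. By Lemma 6(1),(2), for $\delta\le1$,
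$$\mathcal A^n\le\mathcal B^n\le C\delta^{p-1}\mathcal N^n+C_\delta.$$
So $\mathcal N^n$ and $\mathcal A^n$ are bounded.

Along a subsequence, $w_n\to w$ weakly in $W^{1,p}(T)$ and almost everywhere on $T$, and $(u_n,\nabla u_n)\to(u,\nabla u)$ almost everywhere. On each box, $\varphi_{t_n}(w_n)$ is bounded in $W^{1,1}$, hence in $L^2$. Vitali's theorem gives $\frac12\int_Tw^2=1$. Also $\ell_\pm(w)=0$.

Vitali's theorem likewise gives convergence of the part of $\mathcal B^n$ over $\{|u|>\delta\}$. The rest is $O(\delta^{p-1})$, for large $n$ by Lemma 6 and in the limit by Fatou's lemma. Thus $\mathcal B^n\to\mathcal B_0(w)$.

**The limit outside $T$.** Let $g_n=w_n/u_n$, and let $g_n^k$ be its truncation at $\pm k$. Put $\xi_n^k=u_n\nabla g_n^k$. Extend these functions by zero off $\{u_n\ne0\}$.

For fixed $k$, the sequence $\xi_n^k$ is bounded in $L^p(\Omega)$. On $T$ this follows from $|\xi_n^k|\le|\nabla w_n|+k|\nabla u_n|$. Off $T$, for large $n$, (3) gives
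$$|\xi_n^k|^p\le|\nabla u_n|^p+C\mathcal P^n_{t_n}(w_n).$$
By (S3), $u_ng_n^k$ is therefore bounded in $X(\Omega)$. Pass to a subsequence along which it converges weakly and almost everywhere, for every $k\in\mathbb N$.

Since $u\ne0$ almost everywhere in $\Omega$, the functions $g_n$ converge almost everywhere to some $g:\Omega\to[-\infty,\infty]$, with $g=w/u$ on $T$. Its truncations $g^k$ satisfy
$$\xi_n^k=\nabla(u_ng_n^k)-g_n^k\nabla u_n\rightharpoonup u\nabla g^k\quad\text{in }L^p.$$
Moreover, $\mathcal P^n_{t_n}(w_n)\ge W_{t_n}((1+t_ng_n^k)\nabla u_n,\xi_n^k)$.

We apply Ioffe's theorem [11]. It says that the integral of a nonnegative lower semicontinuous integrand, convex in its last variable, is lower semicontinuous under weak $L^1$ convergence of that variable and strong $L^1$ convergence of the others. Hence
$$\int\big[\chi W_0(\nabla u,\nabla w)+(1-\chi)W_0(\nabla u,u\nabla g^k)\big]d\omega\le\liminf\mathcal A^n\le\mathcal B_0(w).\tag{7}$$
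Thus $w\in H^1_{\rm loc}(\{\chi>0\})$, and $\nabla g^k$ is bounded in $L^2_{\rm loc}(\Omega^\pm)$ uniformly in $k$. The sets $\Omega^\pm$ are connected and $g\in L^2(\Delta_\pm)$. Poincaré's inequality therefore gives $g\in H^1_{\rm loc}(\Omega^\pm)$. Extend $w$ as $ug$. Letting $k\to\infty$ in (7) gives $\mathcal A_0(w)\le\mathcal B_0(w)$.

**Behaviour on $\Gamma$.** Near a point of $\Gamma$ where $\chi<1$, Lemma 6(3) gives $w/u,\nabla w\in L^2$ on both sides. So $w$ is in $H^1$ there and has zero trace.

Near a point of $\Gamma$ where $\chi=1$, we already know that $w\in H^1$. If this point is outside $G$, apply Lemma 6(2) to $w_n$ in a small box around it. Fatou's lemma gives $\int w^2/|u|<\infty$ on that box, which forces zero trace. Hence $w\in\mathcal H(u,G)$. ∎

**Lemma 9.** *Assume (6), and assume (R1) for $(u,G)$.*

1. *(R1) holds for $(u_n,G)$ for large $n$.*
2. *If $v_n\in X(u_n,G)$, $v_n\to u$, $\ell_\pm(v_n)=\ell_\pm(u_n)$ and $R(v_n)\le\lambda_n$, then $v_n=u_n$ for large $n$.*
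3. *Let $\tilde u_n\to u$ be eigenfunctions of $\Omega_n$, with eigenvalues $\lambda_n$, that vanish on $\{u_n=0\}\setminus G$. Then $\tilde u_n$ is a multiple of $u_n$ for large $n$.*
4. *If $u$ is $G$-rigid, then so is $u_n$ for large $n$.*

*Proof.* First observe that $\mathcal F^n_t(w)\le0$ and $w|_T=0$ imply $w=0$. Indeed, then $\mathcal A_t^n(w)=0$. So $w/u_n$ is constant on each of the two nodal domains of $u_n$, and it vanishes on $\Delta_\pm$.

Consequently, counterexamples to 1 can be normalized as in Lemma 8, with $t_n=0$. That lemma then contradicts (R1).

For counterexamples to 2, put
$$t_n^2=\int_T\varphi_1(v_n-u_n),\qquad w_n=(v_n-u_n)/t_n.$$
Here $t_n>0$ by (5) and the observation, and $t_n\to0$. By (5) and the identity $\varphi_t(s/t)=t^{-2}\varphi_1(s)$, Lemma 8 applies. It again contradicts (R1).

For 3, note that $\pm\tilde u_n>0$ on $\Delta_\pm$ for large $n$. Choose $a_n,b_n\to1$ such that $v_n=a_n\tilde u_n^+-b_n\tilde u_n^-$ has $\ell_\pm(v_n)=\ell_\pm(u_n)$. By 2, $v_n=u_n$. Differentiability at a regular zero of $u_n$ gives $a_n=b_n$.

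For 4, suppose that normalized eigenfunctions $\tilde u_n$ violate (R2) for $(u_n,G)$. By (S4), we may assume that they converge to an eigenfunction $\tilde u$ of $\Omega$ with eigenvalue $\lambda$. Let $B\Subset\Omega^*\setminus G$ be a disc. The functions $\tilde u_n1_{\{u_n>0\}}$ are bounded in $W^{1,p}(B)$, as one sees by approximating $\tilde u_n\in X(u_n,G)$ by test functions. So their almost everywhere limit $\tilde u1_{\{u>0\}}$ lies in $W^{1,p}(B)$. This forces $\tilde u=0$ on $\Gamma\cap B$.

By Lemma 4, $\tilde u=0$ on $Z\setminus G$. Thus $\tilde u=\pm u$ by (R2), which contradicts 3. ∎

### 4.4. Slits of small capacity suffice

**Lemma 10.** *If $u$ is $G$-rigid, there are cores $H_j$ such that $u$ is $H_j$-rigid and $\operatorname{int}H_j\to\Omega$. They can be chosen so that one component of $\operatorname{int}H_j$ contains $G$ and meets $\Gamma$.*

*Proof.* Add a point of $\Gamma$ to $G$. Fix a compact $K\subset\Omega^*$ with $G\subset\operatorname{int}K$. For small $h$, choose a maximal $h$-separated set $\{P_i\}$ in
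$$\Gamma_h=\{P\in\Gamma\cap K:\operatorname{dist}(P,G)\ge h\}.$$
It has $O(1/h)$ points. Put
$$d=h^{2/(2-p)},\qquad K_h=K\setminus\bigcup_iB(P_i,d).$$
Then $G\subset\operatorname{int}K_h$. Since $d^{2-p}/h=h$, we have $\operatorname{int}K_h\to\operatorname{int}K$.

*We claim that (R1) holds for $K_h$ when $h$ is small.* Otherwise apply Lemma 8, with the constant sequence and the core $K$, to normalized counterexamples $w_h$. They are bounded in $H^1(T)$. They have a nonzero limit $w\in\mathcal H(u,K)$ with $q(w)\le0$ and $\ell_\pm(w)=0$.

Put $e_i=\|\nabla w_h\|_{L^2(B(P_i,2h))}$. Since $w_h=0$ on $\Gamma\cap B(P_i,d)$, its mean over $B(P_i,d)$ is $O(e_i)$. Means over successive dyadic discs differ by $O(e_i)$. So its mean over $B(P_i,2h)$ is $O(e_i\log(1/h))$. The trace inequality and bounded overlap of these discs give
$$\int_{\Gamma_h}w_h^2\,ds\le Ch\log^2(1/h)\sum_ie_i^2\longrightarrow0.$$
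Hence $w\in\mathcal H(u,G)$, contradicting (R1) for $G$. This proves the claim.

Fix a small $h_0$. Then (R1) holds for $K_{h_0}$, and so for each $K_{h_0}\cap K_h$. *We claim that (R2) also holds for $K_{h_0}\cap K_h$ when $h$ is small.* Otherwise normalized counterexamples have a subsequence converging, in norm and locally uniformly, to an eigenfunction. The limit vanishes on $Z\setminus G$, because the points $P_i$ become dense in $(\Gamma\cap K)\setminus G$. It is therefore $\pm u$. This contradicts Lemma 9(3) for the core $K_{h_0}$.

Let $K$ exhaust $\Omega^*$ and take a diagonal sequence. Finally, finitely many components of $\operatorname{int}H_j$ cover $G$, and one of them meets $\Gamma$. Join them by adding compact tubes in $\Omega^+$ and $\Omega^-$. ∎

For a core $H$, put
$$\Omega_H=\{u\ne0\}\cup\operatorname{int}H.$$
This is $\Omega$ slit along the part of $Z$ outside $\operatorname{int}H$. Call an eigenvalue $\lambda$ of $O$ **robust** if, whenever $O_n\to O$, there are eigenvalues of $O_n$ tending to $\lambda$.

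**Lemma 11.** *Let $u$ be $H$-rigid, and let $O$ be a domain with $\{u\ne0\}\subset O\subset\Omega_H$.*

1. *If $z=-u$, or if $z\in X(O)$ and $J(z)<\lambda$, then $c_O(u,z)>\lambda$.*
2. *The eigenvalue $\lambda$ of $O$ is robust.*

*Proof.* Multiply $\ell_\pm$ by constants so that $\ell_\pm(u)=1$. Put
$$\Sigma=\{v\in X(O):\ell_\pm(v)=1,\ \|v-u\|\le\delta\}.$$
By Lemma 9(2), $R>\lambda$ on $\Sigma\setminus\{u\}$ if $\delta$ is small. There is then $\eta>0$ such that
$$R\ge\lambda+\eta\quad\text{on }\Sigma\cap\{\|v-u\|=\delta\}.\tag{8}$$
Otherwise a sequence in this set with $R\to\lambda$ would converge weakly to $u$, with convergence of norms, and hence strongly.

(1) Take $\delta$ so small that, on $\Sigma$, the norms $\|v^\pm\|$ are bounded below and the $2\times2$ matrix with entries $\ell_\pm(v^+),\ell_\pm(v^-)$ is invertible. Let $\mathcal W$ consist of the $v$ with $J(v)<\lambda+\eta$ such that $av^+-bv^-\in\Sigma$ for some $a,b>0$.

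The set $\mathcal W$ is closed in $\{J<\lambda+\eta\}$, because $a,b$ stay in a compact subset of $(0,\infty)$ along convergent sequences. It is open by (2), (8) and the invertibility. It contains $u$. It does not contain $-u$, and $J\ge\lambda$ on it. So $z\notin\mathcal W$, and $c_O(u,z)\ge\lambda+\eta$.

(2) Define the positively homogeneous map
$$\Theta(v)=\big(\ell_+(v)-\ell_-(v),\ \|v-\ell_+(v)u\|-\delta\ell_+(v)\big)\in\mathbb R^2.$$
If $v\ne0$ and $\Theta(v)\in\{0\}\times(-\infty,0]$, then $v/\ell_+(v)\in\Sigma$, so $R(v)\ge\lambda$. By (8), $\Theta\ne0$ on $\{R<\lambda+\eta\}$.

For small $s_0>0$, the path $u+s|u|$, $|s|\le s_0$, has $R\equiv\lambda$. Its image under $\Theta$ crosses from left to right in the open lower half-plane. Its endpoints are not eigenfunctions of $O$, since they are not $C^1$ on the nonempty set $\Gamma\cap O$. So we can prolong it slightly to a path $\gamma$ with the same crossing property, with $R\le\lambda$ throughout and $R<\lambda$ at the endpoints.

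Let $O_n\to O$, and normalize all paths. Consider the paths homotopic to $\pi_n\gamma$, with fixed endpoints, inside $X(O_n)\cap\{R<\lambda+\eta\}$. Let $c_n$ be the infimum of $\max R$ over this class. For large $n$, invariance of the winding number shows that the $\Theta$-image of every such path meets $\{0\}\times(-\infty,0)$. Hence $\lambda\le c_n\le\lambda+o(1)$. By Lemma 3, $c_n$ is an eigenvalue, since otherwise we could take $\mathcal U=\emptyset$. ∎

## 5. The inductive step

A **successor** of an admissible triple $(\Omega,u,\lambda)$ is an admissible triple $(\Omega',u',\lambda')$ such that

- $\Omega'\subset\Omega$ and $|\Omega\setminus\Omega'|=0$;
- $\lambda$ is a robust eigenvalue of $\Omega'$;
- $\lambda'>\lambda$, and $u'$ is unstable.

**Proposition 12.** *If $u$ is unstable and $G$-rigid, there is a successor in which $u'$ is $G$-rigid.*

*Proof.* By Lemma 10, fix a core $H_0$ such that $u$ is $H_0$-rigid and $U=\operatorname{int}H_0$ contains $G$ and meets $\Gamma$. Let $\mathcal L$ be the set of strong limits of the functions $u'$, along sequences of successors with
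$$U\subset\Omega'\to\Omega,\qquad\lambda'\to\lambda.$$
By Lemma 9(4), it suffices to prove that $u\in\mathcal L$.

The set $\mathcal L$ is closed and symmetric. It consists of normalized eigenfunctions of $\Omega$ with eigenvalue $\lambda$, so it is compact in norm and in $C_{\rm loc}(\Omega)$. We will prove the following.

**Claim.** *For each finite $F\subset\Gamma\setminus H_0$ there is $C$ such that, for all small $\rho>0$, some $\tilde u\in\mathcal L$ satisfies $|\tilde u|\le C\rho$ on $F$.*

By compactness, the Claim gives an element of $\mathcal L$ that vanishes on $\Gamma\setminus H_0$, hence on $Z\setminus H_0$. By (R2) this element is $\pm u$, as required.

To prove the Claim, we add a slit of adjustable length at each point of $F$. We choose the length by a version of Struwe's monotonicity trick [15].

By Lemma 10, choose a core $H_1$ for which $u$ is rigid and whose interior contains $H_0\cup F$. Then choose such cores $H_j$, $j\ge2$, with $H_1\subset\operatorname{int}H_j\to\Omega$.

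Near each $P\in F$ use Cartesian coordinates centred at $P$ in which $\Gamma$ is a graph $y=\beta(x)$, with $\beta\in C^2$, $\beta(0)=\beta'(0)=0$ and $|\beta'|\le1$. Let $\varrho$ be the distance to $P$. Take $\rho$ so small that the discs $B(P,2\rho)$ lie in these charts and have disjoint closures in $\operatorname{int}H_1\setminus H_0$. Require also that $\lambda_*(B(P,\rho))>\Lambda$.

Let $r_1\le\rho/10$ be a further small parameter. Constants below may depend on $\Omega$, $u$ and $F$. They do not depend on $\rho$, $r_1$ or later choices.

**Step 1. A competitor that is small near $F$.** We find $j\ge1/r_1$ and $z\in X(\Omega_{H_j})$, as close to $u$ as we wish, such that
$$J(z)<\lambda,\qquad\max_{[u,z]}J\le\lambda+r_1^2,\qquad|u|,|z|\le a:=C_0r_1\ \text{ on each }B(P,5r_1).\tag{9}$$
Here $[u,z]$ is the straight segment.

By instability, there are $z_k\in C_c^\infty(\Omega)$ with $z_k\to u$ and $J(z_k)<\lambda$. Let $\psi_k^\pm\ge0$ minimize $R$ on $X(\{\pm z_k>0\})$, with $M(\psi_k^\pm)=M(u^\pm)$. Then $R(\psi_k^\pm)<\lambda$.

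Any weak limit of $\psi_k^+$ lies in $X(\Omega)=X(\Omega^*)$ and vanishes almost everywhere on $\Omega^-$. It therefore belongs to $X(\Omega^+)$. To see this, use (S3) to reduce to compact support in $\Omega^*$, where the interface is a $C^2$ curve. By (S2), the limit is $u^+$. The norms converge, so the convergence is strong. Likewise $\psi_k^-\to u^-$.

The zero extensions of $\psi_k^\pm$ are weak subsolutions in $D$ of the eigenvalue equation with parameter $\Lambda$. The local maximum estimate [14] and $u(P)=0$ give, for large $k$,
$$\sup_{B(P,5r_1)}\psi_k^\pm\le C\Big(r_1^{-2}\int_{B(P,10r_1)}(\psi_k^\pm)^p\Big)^{1/p}\le C_0r_1.$$
Fix a large $k$ and put $\psi=\psi_k^+-\psi_k^-$. Let $\pi_j$ be the projection onto $X(\Omega_{H_j})$. For large $j$, the function
$$z=\min\{(\pi_j\psi)^+,\psi^+\}-\min\{(\pi_j\psi)^-,\psi^-\}$$
satisfies (9).

**Step 2. The adjustable slits.** For $0<r\le r_1$, obtain $O_r$ from $\Omega_{H_j}$ by deleting the arc $\{(x,\beta(x)):|x|\le r\}$ at each $P\in F$. Each arc lies in $B(P,2r)$. The set $O_r$ is a domain containing $\{u\ne0\}\cup U$, so Lemma 11 applies to it.

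For $v\in[u,z]$, define $\tau_rv\in X(O_r)$ by truncating $v$ at $\pm a(\varrho/(2r)-1)^+$ in each $B(P,5r_1)$. This changes $v$ only in the discs $B(P,4r)$. It increases $E(v^\pm)$ by at most $Ca^pr^{2-p}$, and decreases $M(v^\pm)$ by at most $Ca^pr^2$. Using also the convexity of $E$, we get
$$\max_{[v,\tau_rv]}J\le J(v)+Cr_1^pr^{2-p}.$$
Put $c(r)=c_{O_r}(u,\tau_rz)$. Follow first the segment $[u,\tau_ru]$ and then the path $\tau_r[u,z]$. For small $r_1$ we obtain
$$c(r)\le\lambda+Cr_1^2<\Lambda,\qquad J(\tau_rz)\le J(z)+r_1r^{2-p}.\tag{10}$$

We next construct a flow that stretches the slits. The $C^1$ vector field
$$V_0=(x,\ y-\beta(x)+x\beta'(x))$$
is tangent to $\Gamma$. It satisfies $V_0=(x,y)+O(\varrho^2)$ and $DV_0=I+O(\varrho)$. Fix a smooth nonincreasing $\zeta$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For a constant $A$ chosen in Step 4, put
$$m(\varrho)=\zeta(\varrho/\rho)\exp\Big(-\int_0^\varrho\big(1-\zeta(s/(4r))\big)(2-p-As)\frac{ds}s\Big).$$
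Assume that $4A\rho\le2-p$. Then $m=1$ on $[0,4r]$, and
$$-(2-p-A\varrho)m\le\varrho m'\le0\ \text{ on }[0,\rho],\qquad m+\varrho|m'|\le C(r/\varrho)^{2-p}.\tag{11}$$
Let $V=m(\varrho)V_0$ in each $B(P,2\rho)$, and $V=0$ elsewhere. Its flow $\Phi_s$ maps $O_r$ onto $O_{re^s}$ for small $|s|$.

Composition with this flow transports paths between the two domains. It changes $J$ by a factor $1+O(s)$ and moves the endpoints by $o(1)$. We can restore the endpoints by short segments, since $r\mapsto\tau_rz$ is continuous. It follows that $c(r)$ is continuous.

**Step 3. Choice of length.** Choose $r_0\in(0,r_1)$ with
$$r_1r_0^{2-p}<\min\{\lambda-J(z),\ r_1^2\}.$$
Then $J(\tau_{r_0}z)<\lambda$, so $c(r_0)>\lambda$ by Lemma 11. Put $f(r)=c(r)-r_1r^{2-p}$. For small $r_1$, since $3-p<2$,
$$f(r_0)>\max\{J(z),\lambda-r_1^2\},\qquad f(r_1)\le\lambda+Cr_1^2-r_1^{3-p}<\lambda-r_1^2.$$
Thus $f$ attains its maximum over $[r_0,r_1]$ at some $r<r_1$. Fix this $r$ and put $\lambda'=c(r)$. From $f(r)\ge f(r_0)$ and (10),
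$$\lambda'>\max\{\lambda,J(\tau_rz)\}.$$

Let $s_k\downarrow0$. By maximality, and because $2-p<1$, there are for large $k$ competing paths for $c(re^{s_k})$ on which
$$J\le\lambda'+r_1r^{2-p}s_k.$$
Compose them with $\Phi_{s_k}$ and restore the endpoints by short segments, on which $J<\lambda'$. This gives a minimizing sequence for $c(r)$.

Lemma 5 gives an unstable eigenfunction $u'=\lim f_k$. By Lemma 11, $(O_r,u',\lambda')$ is a successor. Since $R(f_k)\ge\lambda'$, the functions $f_k$ do not come from the short segments. Hence, by (2),
$$R(f_k\circ\Phi_{-s_k})-R(f_k)\le r_1r^{2-p}s_k.$$
Change variables, divide by $s_k$ and pass to the limit. With $\operatorname{div}_\omega V=\omega^{-1}\operatorname{div}(\omega V)$, we obtain
$$\int\Big[|\nabla u'|^p\operatorname{div}_\omega V-p\langle\nabla u'\rangle\cdot DV\nabla u'\Big]d\omega-\lambda'\int|u'|^p\operatorname{div}_\omega V\,d\omega\le r_1r^{2-p}.\tag{12}$$

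**Step 4. The energy near the slits is small.** Let $\nu$ be the radial unit vector. In $B(P,\rho)$,
$$DV=mI+\varrho m'\,\nu\otimes\nu+O(\varrho m),\qquad\operatorname{div}_\omega V=2m+\varrho m'+O(\varrho m).$$
The error constants do not depend on $A$, because $|\varrho m'|\le m$ there. Since $m'\le0$, the bracket in (12) is at least
$$\big((2-p)m+\varrho m'-C_1\varrho m\big)|\nabla u'|^p.$$
Take $A=C_1$. By (11), this is nonnegative in $B(P,\rho)$. In $B(P,4r)$ it is at least $\frac{2-p}2|\nabla u'|^p$.

On $\{\rho<\varrho<2\rho\}$, the bracket is at least $-C(r/\rho)^{2-p}|\nabla u'|^p$. By (S1) and (11), the second integral in (12) is $O(r^{2-p}\rho^p)$. Therefore
$$r^{p-2}\sum_{P\in F}\int_{B(P,4r)}|\nabla u'|^p\le Cr_1+C\rho^p+C\rho^{p-2}\sum_{P\in F}\int_{B(P,2\rho)}|\nabla u'|^p.$$

Now let $r_1\to0$ with $\rho$ fixed. Then $O_r\to\Omega$ and $\lambda'\to\lambda$. By (S4), $u'\to\tilde u\in\mathcal L$ along a subsequence. By (S1), $|\nabla\tilde u|\le C$ near $F$. Consequently, along this subsequence,
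$$\limsup\ r^{p-2}\int_{B(P,4r)}|\nabla u'|^p\le C\rho^p\qquad(P\in F).\tag{13}$$

**Step 5. The limit is small on $F$.** Suppose that $\min_{\partial B(P,\rho)}\tilde u=2b>0$. By (S1), eventually $u'\ge b$ on this circle. Then $u'\ge0$ in $B(P,\rho)$. Otherwise, testing with its negative part in that disc would give $\lambda_*(B(P,\rho))\le\lambda'<\Lambda$.

Put $A'=\|\nabla\log\omega\|_{L^\infty(D)}$ and
$$I(\varrho)=\int_{2r}^\varrho(e^{A's}/s)^{1/(p-1)}ds.$$
Then $\operatorname{div}(\omega\langle\nabla I\rangle)\ge0$. The comparison principle gives $u'\ge bI(\varrho)/I(\rho)$ for $2r<\varrho<\rho$. Since $1/(p-1)>1$, we have $I(3r)\ge cI(\rho)$. So $u'\ge cb$ for $3r\le\varrho\le4r$.

On the other hand, $u'$ has zero trace on the slit. Apply Hölder's inequality on the vertical segments from $(x,\beta(x))$ to $(x,3r)$, for $|x|\le r$. This gives
$$\int_{B(P,4r)}|\nabla u'|^p\ge cb^pr^{2-p}.$$
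By (13), $b\le C\rho$.

Thus $\min_{\partial B(P,\rho)}\tilde u\le C\rho$ in every case. The gradient bound gives $\tilde u(P)\le C\rho$. The same argument applies to $-\tilde u$. This proves the Claim and the proposition. ∎

## 6. Proof of Theorem 1

**The first unstable eigenfunction.** Let $\lambda_0$ be the first eigenvalue of the half-disc $D\cap\{x>0\}$. Since $\omega$ is even in $x$, odd reflection gives a normalized eigenfunction $u_0$ of $D$ with eigenvalue $\lambda_0$.

Put $a^2=3/5$ and $b^2=6/25$. The ellipse $(x-b)^2/b^2+y^2/a^2<1$ lies in the half-disc, because
$$a^2(1-s^2)+b^2(1+s)^2=1-\frac{(3s-2)^2}{25}\le1.$$
Transplant the radial unweighted first eigenfunction of $D$ affinely to this ellipse. Jensen's inequality in the angular variable gives
$$\lambda_0\le\kappa\Big(\frac{a^{-2}+b^{-2}}2\Big)^{p/2}\lambda_D=\kappa\Big(\frac{35}{12}\Big)^{p/2}\lambda_D.$$
Rotating $u_0$ through the angle $\pi$ gives a path from $u_0$ to $-u_0$. By (1), $J\le\kappa^2\lambda_0<\Lambda$ on this path. In particular, $(D,u_0,\lambda_0)$ is admissible.

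The function $u_0$ is rigid for a core consisting of two discs. By Lemma 10, it is rigid for cores $H$ whose slit domains $D_H$ converge to $D$. Choose $\Omega_1=D_H$ so that the projection of the rotation path to $X(\Omega_1)$ still has $J<\Lambda$. By Lemma 11,
$$\lambda_0<\lambda_1:=c_{\Omega_1}(u_0,-u_0)<\Lambda.$$
Lemma 5 gives an admissible triple $(\Omega_1,u_1,\lambda_1)$ with $u_1$ unstable. It is $G_1$-rigid for a core $G_1$ consisting of two discs.

**Iteration.** Suppose that $(\Omega_n,u_n,\lambda_n)$ is admissible, and that $u_n$ is unstable and $G_n$-rigid. Proposition 12 gives a successor $(\Omega_{n+1},u_{n+1},\lambda_{n+1})$ in which $u_{n+1}$ is $G_n$-rigid. Put
$$\varepsilon_n=\tfrac13\min\{\lambda_n-\lambda_{n-1},\ \lambda_{n+1}-\lambda_n\}>0.$$
Apply Lemma 10 to $u_{n+1}$. We can choose a core $G_{n+1}\subset\Omega_{n+1}$, for which $u_{n+1}$ is rigid, such that:

1. $G_n$ lies in one component of $\operatorname{int}G_{n+1}$;
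2. $|\Omega_{n+1}\setminus G_{n+1}|<1/n$;
3. every open $O$ with $\operatorname{int}G_{n+1}\subset O\subset\Omega_{n+1}$ has an eigenvalue within $\varepsilon_n$ of $\lambda_n$.

Property 3 holds for all sufficiently late cores in Lemma 10. Otherwise the offending sets $O$ would converge to $\Omega_{n+1}$, contradicting the robustness of $\lambda_n$.

**The limit.** Put
$$\Omega=\bigcup_n\operatorname{int}G_n.$$
This set is open, and it is connected by property 1. It has full measure in $D$ by property 2, since every $\Omega_n$ does.

The sets $G_n$ increase and the domains $\Omega_n$ decrease. Hence $\operatorname{int}G_{n+1}\subset\Omega\subset\Omega_{n+1}$ for every $n$. By property 3, $\Omega$ has eigenvalues $\mu_n$ with $|\mu_n-\lambda_n|\le\varepsilon_n$. Therefore
$$\mu_1<\mu_2<\mu_3<\cdots<\Lambda.$$
By (S4), their limit is also an eigenvalue. This proves the theorem for $N=2$. The lifting in Section 2 proves it for $N\ge3$. ∎

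## References

1. W. Allegretto, Y. X. Huang, *A Picone's identity for the p-Laplacian and applications*, Nonlinear Anal. 32 (1998).
2. G. Berkolaiko, P. Kuchment, U. Smilansky, *Critical partitions and nodal deficiency of billiard eigenfunctions*, Geom. Funct. Anal. 22 (2012).
3. L. Bers, L. Nirenberg, *On a representation theorem for linear elliptic systems with discontinuous coefficients and its applications*, and *On linear and non-linear elliptic boundary value problems in the plane*, Convegno Internazionale sulle Equazioni Lineari alle Derivate Parziali (Trieste, 1954), Cremonese, 1955.
4. P. A. Binding, B. P. Rynne, *Variational and non-variational eigenvalues of the p-Laplacian*, J. Differential Equations 244 (2008).
5. V. Bobkov, *On Pleijel-type nodal domain bounds for the p-Laplacian*, arXiv:2606.31305.
6. V. Bobkov, *Non-Ljusternik–Schnirelman eigenvalues of the pure p-Laplacian exist*, arXiv:2604.01138.
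7. L. Brasco, G. Franzina, *A pathological example in nonlinear spectral theory*, Adv. Nonlinear Anal. 8 (2019).
8. A. Cianchi, V. Maz'ya, *Second-order two-sided estimates in nonlinear elliptic problems*, Arch. Ration. Mech. Anal. 229 (2018).
9. D. Cioranescu, F. Murat, *A strange term coming from nowhere*, in Topics in the Mathematical Modelling of Composite Materials, Birkhäuser, 1997.
10. H. Hofer, *A geometric description of the neighbourhood of a critical point given by the mountain-pass theorem*, J. London Math. Soc. 31 (1985).
11. A. D. Ioffe, *On lower semicontinuity of integral functionals I*, SIAM J. Control Optim. 15 (1977).
12. P. Lindqvist, *A nonlinear eigenvalue problem*, in Topics in Mathematical Analysis, World Scientific, 2008.
13. C. Mercuri, *Unique continuation, nonexistence and bubbling for the critical p-Laplace equation in the plane*, arXiv:2609.34204; Part II, arXiv:2611.06694.
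14. J. Serrin, *Local behavior of solutions of quasi-linear equations*, Acta Math. 111 (1964).
15. M. Struwe, *The existence of surfaces of constant mean curvature with free boundaries*, Acta Math. 160 (1988).
16. P. Tolksdorf, *Regularity for a more general class of quasilinear elliptic equations*, J. Differential Equations 51 (1984).
17. M. Willem, *Minimax Theorems*, Birkhäuser, 1996.
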